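\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\NS}{\mathsf{NS}}
\newcommand{\Lip}{\mathsf{Lip}}
\newcommand{\bal}{\mathsf{bal}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\wO}{\widetilde O}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

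\title{Surface Area and the Query Complexity of Monotonicity Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the cost of testing monotonicity is controlled by the surface area of the input, with only a polylogarithmic dependence on the dimension. For $f:\zo^n\to[0,1]$, let $\Gamma(f)\ge 1$ be the least number such that the noise sensitivity of $f$ at every rate $t$ is at most $\Gamma(f)\sqrt t$. We give an adaptive tester with one-sided error that is correct on all inputs and makes $(\Gamma(f)/\eps)^2\polylog(n/\eps)$ queries in expectation on input $f$. The exponent of $\Gamma(f)$ is optimal. The theorem is a common generalization of the adaptive testers for halfspaces and for functions of small total influence. It also gives polylogarithmic testers for polynomial threshold functions of constant degree and for intersections of polynomially many halfspaces.

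For functions $f:[0,1]^n\to\bR$ that are $L$-Lipschitz in the Euclidean metric, we obtain an $L^1$ tester with $(L/\eps)^2\polylog(nL/\eps)$ value queries. This is optimal up to logarithms when $L/\eps\le\sqrt n$; the best previous tester used $\wO(\sqrt n L^2/\eps^2)$ derivative queries. Under an $\ell^1$-Lipschitz assumption, we show that the $O(nL/\eps)$ tester of Ferreira Pinto Jr.\ is optimal up to logarithms among all testers, unless $L/\eps$ is exponential in $n$.
\end{abstract}

\section{Introduction}

A monotonicity tester queries a function $f$ on a partially ordered domain, and must tell whether $f$ is monotone or $\eps$-far from every monotone function. For Boolean functions on $\zo^n$ and small constant $\eps$, the worst-case cost is essentially known. About $\sqrt n$ queries suffice \cite{KMS18}, and the exponent $1/2$ cannot be improved even by adaptive algorithms \cite{CCCPS25}.

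The upper bound comes from isoperimetry. Talagrand's inequality \cite{Tal93} and its directed form \cite{KMS18,PRW22} state that every $f:\zo^n\to\zo$ satisfies
\begin{equation}\label{eq:intro}
 d_1^{\mathsf{const}}(f)\lesssim \E\|\nabla f\|_2
 \qquad\text{and}\qquad
 d_1^{\mathsf{mono}}(f)\lesssim \E\|\nabla^- f\|_2 .
\end{equation}
The left-hand sides are the $L^1$ distances to the constant functions and to the monotone functions. Here $\nabla^- f$ keeps only the negative entries of the discrete gradient, and $\lesssim$ hides a universal constant. The quantity $\E\|\nabla f\|_2$ plays the role of surface area. The second inequality thus says that if $f$ is $\eps$-far from monotone, then a piece of its boundary of area $\Omega(\eps)$ faces the wrong way.

Ferreira Pinto Jr.\ \cite{Fer23} brought this connection to Lipschitz functions on $[0,1]^n$, and obtained a tester whose query complexity is linear in $n$. That paper raised two questions about testing. Do $O(\sqrt n)$ queries suffice for functions that are Lipschitz in the Euclidean metric? And is there a lower bound with a strong dependence on $n$ that holds for all testers? The first question was answered, up to a logarithm, in \cite{Fer24}, which also showed that $\sqrt n$ is optimal for a natural class of nonadaptive testers.

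The picture behind \eqref{eq:intro} suggests that much more is true. If the whole boundary has area $\Gamma$, then an $\Omega(\eps/\Gamma)$ fraction of it faces the wrong way, whatever the dimension. We therefore ask: \emph{can monotonicity be tested at a cost that depends on the surface area of the input instead of its dimension?} Two special cases were known. Halfspaces can be tested with $\poly(\log n,1/\eps)$ adaptive queries \cite{BB16,CSTW17}, and functions of total influence at most $I$ with $I\cdot\poly(\log n,1/\eps)$ adaptive queries \cite{CS19}. Neither result implies the other, and neither beats $\sqrt n$ for the intersection of two majorities.

We answer the question affirmatively for all functions, with the optimal exponent. Together with new lower bounds, this also determines, up to logarithms, how the complexity of the problem of \cite{Fer23} depends on the dimension.

\subsection{$L^1$-testing and surface area}

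The domains $\zo^n$ and $[0,1]^n$ carry the coordinatewise order and the uniform measure. We write $d_1(f)$ for the infimum of $\E|f-g|$ over monotone real-valued $g$. As in \cite{BRY14,Fer23}, an \emph{$L^1$ monotonicity tester} accepts monotone $f$ and rejects $f$ with $d_1(f)>\eps$, each with probability at least $2/3$. It has \emph{one-sided error} if it never rejects a monotone function. For Boolean $f$ this is ordinary testing in Hamming distance. Our algorithms only ask for values $f(x)$. Our lower bounds also allow \emph{directional derivative queries}, which return $\langle v,\nabla f(x)\rangle$ for any chosen $x$ and $v\in\bR^n$.

\begin{definition}
Let $f:\zo^n\to[0,1]$ and $0<t\le1$. The \emph{noise sensitivity} of $f$ is $\NS_t(f)=\E|f(x)-f(y)|$, where $x$ is uniform and $y$ is obtained by resampling each coordinate of $x$ independently with probability $t$. The \emph{surface area parameter} of $f$ is
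\[
 \Gamma(f)=\max\Big\{1,\ \sup_{0<t\le1}\frac{\NS_t(f)}{\sqrt t}\Big\}.
\]
\end{definition}

We always have $\Gamma(f)\lesssim 1+\E\|\nabla f\|_2$ (see Section~\ref{sec:finish}), so our bounds also hold for the surface area in \eqref{eq:intro}.

For Borel $f:[0,1]^n\to[0,1]$, the corresponding quantity is the \emph{total variation} $V(f)$. It is the infimum of $\liminf_j\E\|\nabla f_j\|_2$ over sequences $f_j\in C^1([0,1]^n)$ that converge to $f$ in $L^1$. For the indicator of a set, it is the perimeter of the set inside the cube. We write $\Lip_q(f)$ for the least $L$ such that $|f(x)-f(y)|\le L\|x-y\|_q$ for all $x,y$.

Throughout, $\wO$, $\widetilde\Omega$ and $\widetilde\Theta$ hide factors polylogarithmic in their argument \emph{and in $n$}.

\subsection{Results and main ideas}

\subsubsection{Testing monotonicity on the Boolean cube}

Our main theorem makes no promise about the input, and the tester is not told $\Gamma(f)$.

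\begin{theorem}\label{thm:main}
There is an adaptive $L^1$ monotonicity tester with one-sided error for functions $f:\zo^n\to[0,1]$ which, given only $n$ and $\eps\in(0,1]$, makes
\[
 O\Big(\frac{\Gamma(f)^2}{\eps^2}\log^{14}\frac{2n}{\eps}\Big)
\]
queries in expectation on every input $f$.
\end{theorem}

Known bounds on noise sensitivity now translate into query bounds.

\begin{corollary}\label{cor:classes}
The expected number of queries made by the tester of Theorem~\ref{thm:main} is
\begin{enumerate}
\item $\wO\big((1+\E\|\nabla f\|_2)^2/\eps^2\big)$ on every $f$;
\item $\wO\big((1+I(f))/\eps^2\big)$ on every $f$, where $I(f)=\E\|\nabla f\|_1$ is the total influence;
\item $\wO(\sqrt n/\eps^2)$ on every monotone $f$;
\item $\wO(\log(2k)/\eps^2)$ on every intersection of $k$ halfspaces;
\item $(\log (2n/\eps))^{O_d(1)}/\eps^2$ on every polynomial threshold function of degree $d$.
\end{enumerate}
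\end{corollary}

The recent preprint \cite{Ope26} on the Gotsman--Linial conjecture, combined with \cite[Proposition~9.1]{DRST09}, gives $\Gamma(f)=O(d)$ in the last item, which then reads $\wO(d^2/\eps^2)$.

The exponent of $\Gamma(f)$ is optimal. Suppose a tester had expected cost $\Gamma(f)^{2-c}\poly(\log n,1/\eps)$ for some $c>0$. Monotone functions have $\Gamma(f)\le n^{1/4}$, so we could stop it and reject after $n^{1/2-c/4}\poly(\log n,1/\eps)$ queries. This would contradict \cite{CCCPS25}. Adaptivity is necessary as well, because the polynomial nonadaptive lower bound of \cite{CDST15} holds for halfspaces.

\paragraph{Main ideas.}
Suppose $f$ is Boolean and $\eps$-far from monotone, write $\Gamma=\Gamma(f)$, and ignore logarithms. We apply a directed inequality (Theorem~\ref{thm:degree}) to a smoothing of $f$. It provides a number $m$ and, at each point, a set of at most $m$ directions, such that the negative derivatives in these directions have total magnitude $\eps\sqrt m$ on average.

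Now pass to a random subcube in which each coordinate is free with probability $t$. The free directions carry total magnitude $t\eps\sqrt m$ on average. By Cauchy--Schwarz, a subcube carries at most about $\sqrt{tm}$. So the violations are spread over at least an $\eps\sqrt t$ fraction of the subcubes. On the other hand, $f$ is nearly constant on all but a $\Gamma\sqrt t$ fraction of the subcubes. The ratio of these fractions is $\eps/\Gamma$ \emph{at every scale $t$}.

Both fractions may be polynomially small in $n$, so we cannot find such subcubes by direct sampling. We reach them by a branching process. With $K\approx\Gamma/\eps$, each subcube has $K$ random children, each of which keeps a $1/K^2$ fraction of the free coordinates. We discard the children on which $f$ looks constant. The expected population is then at most about $\Gamma$ in every generation. Once a single relevant direction remains free, a local search finds a violated edge.

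The main difficulty is that the discarded subcubes might carry the violations. There can be $\Theta(\log n)$ generations, so we cannot afford to lose even a constant factor in each. Lemmas~\ref{lem:clip} and~\ref{lem:transfer} show that we lose only a factor $1+O(1/\log n)$, plus an additive error. That error is the probability of an event which the algorithm can observe. The algorithm raises an \emph{alarm} when it sees this event and doubles $K$, which is why it needs no promise on $f$.

\subsubsection{Testing monotonicity on the unit cube}

A random order-preserving map from a Boolean cube into $[0,1]^n$ transfers the tester to the continuous setting.

\begin{theorem}\label{thm:cube}
There are adaptive $L^1$ monotonicity testers with one-sided error, using only value queries, with the following worst-case query complexities.
\begin{enumerate}
\item For $f:[0,1]^n\to[0,1]$ with $V(f)\le\Gamma$, where $\eps\le1\le\Gamma$: $O\big((\Gamma/\eps)^2\log^{14}(2n\Gamma/\eps)\big)$.
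\item For $f:[0,1]^n\to\bR$ with $\Lip_2(f)\le L$, where $\eps\le L$: $O\big((L/\eps)^2\log^{15}(2nL/\eps)\big)$.
\end{enumerate}
\end{theorem}

For $q\in[1,2]$ we have $\Lip_2(f)\le n^{1/q-1/2}\Lip_q(f)$. So $\wO(n^{2/q-1}L^2/\eps^2)$ queries suffice when $\Lip_q(f)\le L$.

\subsubsection{Lower bounds}

\begin{theorem}\label{thm:lower}
Consider $L^1$ monotonicity testers for $f:[0,1]^n\to\bR$ that may be adaptive, may have two-sided error, and may use both value and directional derivative queries.
\begin{enumerate}
\item Let $q\in[1,2]$ and $\eps\le L/10$. Under the promise $\Lip_q(f)\le L$, every tester makes
\[
 \Omega\big(\min\{n,\ n^{2/q-1}L^2/\eps^2\}/\log(2n)\big)
\]
queries.
\item Let $c_0\le L/\eps\le2^{n/2}$, where $c_0$ is a universal constant. Under the promise $\Lip_1(f)\le L$, every tester makes $\Omega\big((nL/\eps)/\log^2(nL/\eps)\big)$ queries.
\end{enumerate}
\end{theorem}

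For constant $L/\eps\ge10$, the query complexity under an $\ell^q$-Lipschitz promise is therefore $\widetilde\Theta(n^{2/q-1})$ for every $q\in[1,2]$. The second item answers the lower bound question of \cite{Fer23}: its $O(nL/\eps)$ tester is optimal up to logarithms among all testers. Table~\ref{tab:results} compares our bounds with earlier ones.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l||l|l}
\textbf{Input} & \textbf{Prior works} & \textbf{This work}\\ \hline\hline
Any $f:\zo^n\to\zo$ & $\wO(\sqrt n/\eps^2)$ n.a.\ \cite{KMS18} & $\wO(\Gamma(f)^2/\eps^2)$\\
 & $I(f)\poly(\log n,1/\eps)$ \cite{CS19} & \\ \hline
Halfspace & $\poly(\log n,1/\eps)$ \cite{CSTW17} & $\wO(1/\eps^2)$\\ \hline
Threshold function of degree $O(1)$ & as in the first row & $\wO(1/\eps^2)$\\ \hline\hline
$f:[0,1]^n\to\bR$, $\Lip_2(f)\le L$ & $\wO(\sqrt nL^2/\eps^2)$ n.a.\ \cite{Fer24} & $\widetilde\Theta(L^2/\eps^2)$\\ \hline
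$f:[0,1]^n\to\bR$, $\Lip_1(f)\le L$ & $\Theta(nL/\eps)$ p.d.t.\ \cite{Fer23} & $\widetilde\Omega(nL/\eps)$, all testers
\end{tabular}
\caption{Query complexity of monotonicity testing. Here n.a.\ means nonadaptive, and p.d.t.\ means testers restricted to partial derivative queries. Our testers are adaptive. Our lower bounds in the last two rows assume $L/\eps\le\sqrt n$ and $L/\eps\le2^{n/2}$, respectively.}
\label{tab:results}
\end{table}

\subsection{Discussion and open questions}

\paragraph{Dependence on the parameters.}
We have not optimized the logarithms. We do not know whether a Euclidean Lipschitz promise allows a query complexity that is entirely independent of $n$. For Boolean functions we claim optimality only for the exponent of $\Gamma(f)$, and not for the joint dependence on $\Gamma(f)$ and $\eps$.

\paragraph{Other product domains.}
The definition of $\Gamma(f)$ makes sense on any product of totally ordered probability spaces, including hypergrids. Does Theorem~\ref{thm:main} hold in that generality? On the unit cube, our proof needs a bound on $V(f)$.

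\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and states the two isoperimetric results on which our theorems rely. Section~\ref{sec:ineq} proves the directed inequalities. Sections~\ref{sec:tester}, \ref{sec:cube} and~\ref{sec:lower} prove Theorems~\ref{thm:main}, \ref{thm:cube} and~\ref{thm:lower}. Section~\ref{sec:prior} reviews earlier work and the origins of our techniques.

\section{Preliminaries}\label{sec:prelim}

We write $a^+=\max\{a,0\}$ and $a^-=\max\{-a,0\}$. For $x\in\zo^n$, the point $x^{\oplus i}$ is $x$ with coordinate $i$ flipped, and $x^{i\to b}$ is $x$ with coordinate $i$ set to $b$. We let $\partial_if(x)=f(x^{i\to1})-f(x^{i\to0})$ and $\nabla f=(\partial_1f,\dots,\partial_nf)$. The edge $\{x,x^{\oplus i}\}$ is \emph{violated} if $\partial_if(x)<0$.

\subsection{Subcubes and noise}

The notation $T\subseteq_pS$ means that $T$ contains each element of $S$ independently with probability $p$. The \emph{subcube} $C=C(x,S)$ consists of the points that agree with $x$ outside $S$, and $S(C)=S$ is its set of \emph{free} coordinates. Let $\cR_p(C)$ be the distribution of $C(x,T)$, where $x\in C$ is uniform and $T\subseteq_pS(C)$ is independent of $x$. We abbreviate $\cR_p=\cR_p(\zo^n)$. If $C\sim\cR_p$ and $C'\sim\cR_{p'}(C)$, then $C'\sim\cR_{pp'}$.

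For $y\in C$, let $\cN_\tau(y,C)$ be the distribution of a uniform point of $C(y,T)$, where $T\subseteq_\tau S(C)$. Given a Boolean function $f$, define
\[
 \mu(C)=\E_{x\in C}f(x),\qquad v(C)=2\mu(C)(1-\mu(C)),\qquad
 \nu_\tau(y,C)=\Pr_{z\sim\cN_\tau(y,C)}[f(z)\ne f(y)].
\]
Thus $v(C)$ is the probability that $f$ differs on two independent uniform points of $C$, and
\begin{equation}\label{eq:ns}
 \E_{C\sim\cR_p}v(C)=\NS_p(f),\qquad
 \E_{C\sim\cR_p}\E_{y\in C}\,\nu_\tau(y,C)=\NS_{p\tau}(f).
\end{equation}

For $f:\zo^n\to[0,1]$ and $\lambda\in[0,1]$, let $f_\lambda=\mathbf 1[f>\lambda]$. Then
\begin{equation}\label{eq:thresholds}
 \NS_t(f)=\int_0^1\NS_t(f_\lambda)\,d\lambda,\qquad
 d_1(f)\le\int_0^1d_1(f_\lambda)\,d\lambda .
\end{equation}
The inequality follows by integrating the best monotone approximations of the $f_\lambda$ (see \cite{BRY14}). For Boolean $f$, rounding a monotone approximation at a random threshold shows that $d_1(f)$ equals the Hamming distance to the monotone Boolean functions.

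\subsection{Known inequalities}

The first fact is the robust directed Talagrand inequality \cite[Theorem~1.9]{KMS18}, in the form without logarithmic loss due to \cite{PRW22}.

\begin{fact}\label{fact:kms}
Let $f:\zo^n\to\zo$. Assign each violated edge to one of its two endpoints arbitrarily, and let $\deg(x)$ be the number of edges assigned to $x$. Then $d_1(f)\lesssim\E_x\sqrt{\deg(x)}$.
\end{fact}

\begin{fact}[\cite{BH97}]\label{fact:bh}
Let $U,U'\in\bR^n$ be independent, each with independent coordinates of density $\frac12e^{-|u|}$. Every Lipschitz $H:\bR^n\to\bR$ satisfies $\E|H(U)-H(U')|\lesssim\E\|\nabla H(U)\|_2$.
\end{fact}

We also use two elementary bounds. If $Z$ is binomial with mean at most $a$, where $a\ge1$, then the Chernoff bound gives
\begin{equation}\label{eq:chernoff}
 \Pr[Z>\ell a]\le(e/\ell)^{\ell a}\le2^{-\ell}\qquad\text{for }\ell\ge6.
\end{equation}
If independent events have probabilities $\alpha_i$ and their union has probability at most $P<1$, then
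\begin{equation}\label{eq:union}
 \textstyle\sum_i\alpha_i\le-\ln(1-P)\le P/(1-P).
\end{equation}

\section{Directed inequalities for random restrictions}\label{sec:ineq}

We first show that the distance to monotonicity is witnessed by a subgraph of bounded degree. We then show that negative derivatives survive when we restrict $f$ and discard the nearly constant subcubes.

\subsection{A bounded-degree witness}

For a set $G$ of edges of the Boolean cube, let $G(x)=\{i:\{x,x^{\oplus i}\}\in G\}$. The next theorem is a real-valued counterpart of \cite[Lemma~7.1]{KMS18}.

\begin{theorem}\label{thm:degree}
For every $g:\zo^n\to[0,1]$, there are a power of four $m$, with $1\le m<4n$, and an edge set $G$ of maximum degree at most $m$ such that
\[
 d_1(g)\lesssim\frac{\log(2n)}{\sqrt m}\ \E_x\sum_{i\in G(x)}(\partial_ig(x))^- .
\]
\end{theorem}

\begin{proof}
Give each violated edge $e=\{x,x^{\oplus i}\}$ the weight $a(e)=(\partial_ig(x))^-$. Process these edges in order of nonincreasing weight. Put each one in the first of the classes $G_0,G_1,\dots$, say $G_j$, in which both of its endpoints currently have degree less than $4^j$. Then $G_j$ has maximum degree at most $4^j$, and only classes with $j\le\lceil\log_4n\rceil$ are used. Let $W_j(x)$ be the final total weight of the edges of $G_j$ at $x$.

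If $e\in G_j$ with $j\ge1$, then some endpoint $x$ of $e$ has $4^{j-1}$ edges in $G_{j-1}$ of weight at least $a(e)$. Assign $e$ to such an endpoint, so that $a(e)\le W_{j-1}(x)/4^{j-1}$. Assign each $e\in G_0$ to either endpoint $x$, so that $a(e)=W_0(x)$.

Let $\deg_{\lambda,j}(x)\le4^j$ count the edges of $G_j$ that are assigned to $x$ and violated by $g_\lambda$. An edge $e$ at $x$ is violated by $g_\lambda$ only if it is violated by $g$ and $|\lambda-g(x)|\le a(e)$. Hence
\[
 \int_0^1\sqrt{\deg_{\lambda,0}(x)}\,d\lambda\le2W_0(x),\qquad
 \int_0^1\sqrt{\deg_{\lambda,j}(x)}\,d\lambda\le2^j\cdot\frac{2W_{j-1}(x)}{4^{j-1}}=\frac{4W_{j-1}(x)}{2^{j-1}}\quad(j\ge1).
\]
By \eqref{eq:thresholds}, Fact~\ref{fact:kms} and the subadditivity of the square root, $d_1(g)\lesssim\sum_j2^{-j}\E_xW_j(x)$. Take $m=4^j$ and $G=G_j$ for the largest term.
\end{proof}

\subsection{Passing to balanced subcubes}

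Fix $f:\zo^n\to\zo$ and an integer $\ell\ge16$, and put $\kappa=(1-1/\ell)^{-1}$. Call a subcube $C$ \emph{balanced} if $\frac1{4\ell}\le\mu(C)\le1-\frac1{4\ell}$, and let $\bal(C)\in\zo$ indicate this. For $i\in[n]$ and $B\subseteq[n]$, define
\[
 w_i(C)=\mathbf 1[i\in S(C)]\cdot\big(\E_{x\in C}\,\partial_if(x)\big)^-,\qquad
 \sigma_B(C)=\sum_{i\in B}w_i(C).
\]
In the next two lemmas, $C$ is any subcube, $p\in(0,1)$, $C'\sim\cR_p(C)$, and $\delta=\E\,v(C')$. The first lemma approximates $f$ by a function whose negative derivatives come only from balanced subcubes.

\begin{lemma}\label{lem:clip}
There is a function $g:C\to[0,1]$ with $\E_{x\in C}|f(x)-g(x)|\le\delta$ such that, for all $x\in C$ and $i\in S(C)$,
\begin{equation}\label{eq:clip}
 (\partial_ig(x))^-\le\frac\kappa p\ \E_{T\subseteq_pS(C)}\big[\bal(C(x,T))\,w_i(C(x,T))\big].
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ equal $0$ on $[0,\frac1{2\ell}]$, equal $1$ on $[1-\frac1{2\ell},1]$, and be linear in between, where its slope is $\kappa$. Define
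\[
 g(x)=\E_{T\subseteq_pS(C)}\ \phi\big(\mu(C(x,T))\big).
\]
On a subcube with mean $\mu\le1/2$, the average of $|f-\phi(\mu)|$ is $\mu+\phi(\mu)(1-2\mu)$. This is at most $2\mu(1-\mu)$ because $\phi(\mu)\le\mu$. The case $\mu\ge1/2$ is symmetric. By convexity, $\E|f-g|\le\E\,v(C')=\delta$.

Sets $T$ that contain $i$ contribute nothing to $\partial_ig(x)$. A set $T$ with $i\notin T$ contributes $\phi(\mu_1)-\phi(\mu_0)$, where $\mu_b$ is the mean of $f$ on the half of $D=C(x,T\cup\{i\})$ whose $i$-th coordinate is $b$. If $\mu(D)<\frac1{4\ell}$, then $\mu_0,\mu_1\le2\mu(D)<\frac1{2\ell}$ and the contribution is zero. The same holds if $\mu(D)>1-\frac1{4\ell}$. Otherwise, the contribution is at least $-\kappa(\mu_1-\mu_0)^-=-\kappa w_i(D)$. The law of $T\cup\{i\}$ given $i\notin T$ is the law of $T$ given $i\in T$, so
\[
 (\partial_ig(x))^-\le\kappa\,\E\big[\bal(C(x,T))\,w_i(C(x,T))\ \big|\ i\in T\big].
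\]
This is \eqref{eq:clip}, since $w_i(C(x,T))=0$ when $i\notin T$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $B\subseteq[n]$ and $r=|B\cap S(C)|$. Then
\begin{enumerate}
\item[(a)] $\sigma_B(C)\le\sqrt r$;
\item[(b)] $\sigma_B(C)\le\frac1p\,\E\,\sigma_B(C')$;
\item[(c)] $\sigma_B(C)\le\frac\kappa p\,\E[\bal(C')\sigma_B(C')]+\sqrt r\,(\ell\delta+2^{-\ell})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=\{i\in B:w_i(C)>0\}$, so that $|A|\le r$, and let $Z(x)=\sum_{i\in A}(2x_i-1)$. For uniform $x\in C$, every function $u$ on $C$ satisfies $\sum_{i\in A}\E\,\partial_iu=2\E[uZ]$. Therefore
\[
 \sigma_B(C)=-2\E[fZ]=\E[(1-2f)Z]\le(\E Z^2)^{1/2}\le\sqrt r,
\]
which is (a).

For $i\in S(C)$, a uniform point of $C'$ is uniform in $C$ even conditioned on $i\in S(C')$. By convexity, $w_i(C)\le\E[w_i(C')\mid i\in S(C')]=\frac1p\E\,w_i(C')$. Summing over $i$ gives (b).

For (c), take $g$ from Lemma~\ref{lem:clip} and write
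\[
 \sigma_B(C)=-\sum_{i\in A}\E\,\partial_ig+2\E[(g-f)Z].
\]
By \eqref{eq:clip}, the first term is at most $\frac\kappa p\E[\bal(C')\sigma_B(C')]$. Since $|g-f|\le1$ and $\E|g-f|\le\delta$, Hoeffding's inequality bounds the second term by
\[
 \ell\sqrt r\,\delta+2\,\E\Big(|Z|-\frac{\ell\sqrt r}2\Big)^+
 \le\ell\sqrt r\,\delta+4\sqrt r\int_{\ell/2}^\infty e^{-s^2/2}\,ds
 \le\sqrt r\,(\ell\delta+2^{-\ell}).\qedhere
\]
\end{proof}

\section{Testing monotonicity on the Boolean cube}\label{sec:tester}

We first describe one \emph{round} of the tester for a Boolean function $f$. Its parameters are an integer $\ell\ge16+\log_2n$ and a power of two $K$ with $2\le K\le2^\ell$. A round \emph{halts} if it raises an alarm or reports a violated edge. Every random draw uses fresh randomness.

\medskip
\noindent\textsc{Round}. For each power of four $m$ with $1\le m<4n$, run \textsc{Search}$(\zo^n,m)$.

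\medskip
\noindent\textsc{Search}$(C,m)$.
\begin{enumerate}
\item Draw $C'\sim\cR_{1/K^2}(C)$ and two independent uniform points of $C'$. If $f$ differs on them, \textbf{raise an alarm}.
\item If $m\le K^2$, repeat $\sqrt m$ times: draw $C'\sim\cR_{1/m}(C)$ and a uniform $y\in C'$, and run \textsc{Probe}$(y,C')$.
\item If $m>K^2$, repeat $K$ times: draw $C'\sim\cR_{1/K^2}(C)$ and $\ell^2$ pairs of independent uniform points of $C'$; if $f$ differs on some pair, run \textsc{Search}$(C',m/K^2)$.
\end{enumerate}

\noindent\textsc{Probe}$(y,C)$. The test \textsc{Unstable}$(\tau)$ draws $16\ell$ points from $\cN_\tau(y,C)$, and is true if $f$ differs from $f(y)$ on at least one of them.
\begin{enumerate}
\item If \textsc{Unstable}$(1/K^2)$, \textbf{raise an alarm}.
\item For $\tau=1,\frac12,\frac14,\dots,1/K^2$: if $\tau=1$ or \textsc{Unstable}$(2\tau)$, perform the following \emph{trial} $4/\tau$ times. Draw $T\subseteq_\tau S(C)$ and independent uniform points $z^1,\dots,z^\ell\in C(y,T)$. If exactly one $i\in T$ satisfies
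\begin{equation}\label{eq:pattern}
 z^a_i\ne y_i\iff f(z^a)\ne f(y)\qquad\text{for all }a\in[\ell],
\end{equation}
then query $f(y^{\oplus i})$, and \textbf{report} the edge $\{y,y^{\oplus i}\}$ if it is violated.
\end{enumerate}

\subsection{Finding a violated edge}

Let $h(y,C)$ be the probability that \textsc{Probe}$(y,C)$ halts.

\begin{lemma}\label{lem:probe}
For every subcube $C$, every $y\in C$ and every $i\in S(C)$,
\[
 (\partial_if(y))^-\le2\big(h(y,C)+h(y^{\oplus i},C)\big).
\]
Consequently, $w_i(C)\le4\,\E_{y\in C}\,h(y,C)$.
\end{lemma}

\begin{proof}
Suppose $\{y,y^{\oplus i}\}$ is violated. It suffices to show that \textsc{Probe} halts with probability at least $1/2$ from one of the two endpoints. Call a point $u$ \emph{$\tau$-persistent} if $\nu_\tau(u,C)\le\frac1{8\ell}$. At a point that is not $\tau$-persistent, \textsc{Unstable}$(\tau)$ is true with probability at least $1-e^{-2}$. So if an endpoint is not $(1/K^2)$-persistent, Step~1 gives the claim.

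Otherwise, let $\tau$ be the largest scale in Step~2 at which both endpoints are persistent. Either $\tau=1$, or one endpoint, say $y$, is not $2\tau$-persistent. In both cases, with probability at least $1-e^{-2}$, \textsc{Probe}$(y,C)$ performs the trials at scale $\tau$ or halts before reaching them.

Consider one such trial, and condition on $i\in T$, which has probability $\tau$. Let $z$ be obtained from $y$ by resampling each coordinate in $S(C)\setminus\{i\}$ with probability $\tau$. Each $z^a$ is distributed as $z$ or $z^{\oplus i}$, with equal probability. Since $f(y)\ne f(y^{\oplus i})$, the equivalence in \eqref{eq:pattern} fails for a given $a$ with probability
\[
 \tfrac12\Pr[f(z)\ne f(y)]+\tfrac12\Pr[f(z^{\oplus i})\ne f(y^{\oplus i})]
 \le\nu_\tau(y,C)+\nu_\tau(y^{\oplus i},C)\le\frac1{4\ell}.
\]
The first inequality holds because $\cN_\tau$ leaves coordinate $i$ unchanged with probability at least $1/2$. Hence $i$ satisfies \eqref{eq:pattern} with probability at least $3/4$.

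Given $T$, the vectors $(z^a_j\oplus y_j)_{a\in[\ell]}$ for $j\in T$ are independent and uniform. So another coordinate has the same vector as $i$ with probability at most $n2^{-\ell}\le1/4$. Removing the conditioning, a trial reports the edge with probability at least $\tau/2$. It follows that $h(y,C)\ge(1-e^{-2})^2>1/2$.
\end{proof}

\subsection{Far functions cause a round to halt}

\begin{proposition}\label{prop:halt}
Let $P$ be the probability that \textsc{Round} halts on $f:\zo^n\to\zo$. Then
\[
 d_1(f)\lesssim\ell^{5/2}P+\ell^4n^22^{-\ell}.
\]
\end{proposition}

\begin{proof}
We may assume $P\le1/2$. Let $g$ be given by Lemma~\ref{lem:clip} for $C=\zo^n$ and $p=1/K^2$. The corresponding $\delta$ is the probability of an alarm in Step~1 of \textsc{Search}$(\zo^n,1)$, so $d_1(f)\le P+d_1(g)$. Apply Theorem~\ref{thm:degree} to $g$ to obtain $m$ and $G$, and let
\[
 W=\E_x\sum_{i\in G(x)}(\partial_ig(x))^- .
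\]
Since $d_1(g)\lesssim\ell\,W/\sqrt m$, it suffices to prove
\begin{equation}\label{eq:goal}
 W/\sqrt m\lesssim\ell^{3/2}P+\ell^3n^22^{-\ell}.
\end{equation}
We will use that \textsc{Search}$(\zo^n,m)$, run by itself, halts with probability at most $P$.

\medskip
\noindent\textbf{Case 1: $m\le K^2$.}
Let $\zeta\in\zo^n$ have independent coordinates that equal $1$ with probability $p/2$. Since $\partial_if$ does not depend on coordinate $i$, \eqref{eq:clip} and convexity give
\[
 (\partial_ig(x))^-\le\kappa\,\E_\zeta\,(\partial_if(x\oplus\zeta))^-.
\]
Let $x$, $\zeta$ and $S\subseteq_{1/m}[n]$ be independent, with $x$ uniform. Put $y=x\oplus\zeta$ and $C=C(y,S)$. By Lemma~\ref{lem:probe},
\[
 W\le\kappa m\,\E\sum_{i\in G(x)\cap S}(\partial_if(y))^-
 \le2\kappa m\,\E\sum_{i\in G(x)\cap S}\big(h(y,C)+h(y^{\oplus i},C)\big).
\]
For fixed $i\in S$, replacing $x$ by $x^{\oplus i}$ preserves both $C$ and the condition $i\in G(x)$, and it exchanges $y$ with $y^{\oplus i}$. The two terms therefore contribute equally. As $|G(x)|\le m$, \eqref{eq:chernoff} gives
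\[
 W\le4\kappa m\,\E\big[|G(x)\cap S|\,h(y,C)\big]\le4\kappa m\,(\ell\alpha+n2^{-\ell}),
\]
where $\alpha=\E\,h(y,C)$. This $\alpha$ is the halting probability of one iteration of Step~2 of \textsc{Search}$(\zo^n,m)$. By \eqref{eq:union} we have $\sqrt m\,\alpha\le2P$, and \eqref{eq:goal} follows.

\medskip
\noindent\textbf{Case 2: $m>K^2$.}
Let $J\ge1$ be the least integer with $m/K^{2J}\le K^2$, and note that $J+1\le\ell$. Put
\[
 m_j=m/K^{2j}\quad(0\le j\le J),\qquad m_{J+1}=1,\qquad k_j=\sqrt{m_j/m_{j+1}}\quad(0\le j\le J).
\]
Thus \textsc{Search}$(C,m_j)$ has $k_j$ iterations, each of which draws $C'\sim\cR_{1/k_j^2}(C)$. Let $\pi_j(C)$ be its halting probability, and let $\alpha_j(C)$ be the halting probability of one iteration. Let $\pi_{J+1}(C)=\E_{y\in C}\,h(y,C)$.

A balanced subcube has $v(C')\ge\frac1{4\ell}$. It therefore passes the test in Step~3 with probability at least $1-e^{-\ell/4}\ge1/\kappa$. Hence
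\begin{equation}\label{eq:alpha}
 \E[\bal(C')\pi_{j+1}(C')]\le\kappa\,\alpha_j(C)\quad(j<J),\qquad
 \E\,\pi_{J+1}(C')=\alpha_J(C).
\end{equation}

Fix a set $B\subseteq[n]$ with $|B|\le m$, and let $s_j(C)=\sigma_B(C)/\sqrt{\ell m_j}$. Call $C$ \emph{$j$-crowded} if $|B\cap S(C)|>\ell m_j$. To account for crowded subcubes, define
\begin{gather*}
 c_j(C)=\sqrt n\cdot\mathbf 1[C\text{ is $j$-crowded}]+2^{-\ell},\\
 e_{J+1}(C)=c_{J+1}(C),\qquad e_j(C)=c_j(C)+k_j\,\E\,e_{j+1}(C')\quad(j\le J).
\end{gather*}
We claim that for $1\le j\le J+1$ and every subcube $C$,
\begin{equation}\label{eq:induction}
 s_j(C)\le A_j\big(\pi_j(C)+e_j(C)\big),\qquad\text{where }A_j=\ell\,\kappa^{3(J+1-j)}.
\end{equation}

We use downward induction on $j$. If $C$ is $j$-crowded, then $s_j(C)\le\sqrt n\le e_j(C)$ by Lemma~\ref{lem:transfer}(a). So assume it is not, in which case the same lemma gives $s_j(C)\le1$. For $j=J+1$, Lemma~\ref{lem:probe} gives $s_j(C)\le4\sqrt\ell\,\pi_j(C)\le\ell\,\pi_j(C)$, as required.

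Now let $j\le J$. If $\pi_j(C)\ge1/\ell$, then \eqref{eq:induction} follows from $s_j(C)\le1$. Otherwise, let $\delta$ be the probability of an alarm in Step~1 of \textsc{Search}$(C,m_j)$. By \eqref{eq:union},
\begin{equation}\label{eq:linear}
 \delta+k_j\alpha_j(C)\le\kappa\,\pi_j(C).
\end{equation}
For $j<J$, we apply Lemma~\ref{lem:transfer}(c), then the induction hypothesis with \eqref{eq:alpha} and $A_{j+1}\ge\ell$, and finally \eqref{eq:linear}:
\begin{align*}
 s_j(C)&\le\kappa k_j\,\E[\bal(C')s_{j+1}(C')]+\ell\delta+2^{-\ell}\\
 &\le\kappa^2A_{j+1}\big(k_j\alpha_j(C)+\delta+e_j(C)\big)\\
 &\le\kappa^3A_{j+1}\big(\pi_j(C)+e_j(C)\big).
\end{align*}
For $j=J$, Lemma~\ref{lem:transfer}(b) gives $s_J(C)\le k_J\,\E\,s_{J+1}(C')\le A_{J+1}(k_J\alpha_J(C)+e_J(C))$, and \eqref{eq:linear} again finishes the step. This proves \eqref{eq:induction}. Note that $A_1\le\ell\kappa^{3\ell}\le64\ell$.

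Next we bound the error term. For any fixed $x$ and for $T\subseteq_p[n]$, unfolding the recursion and using \eqref{eq:chernoff} and $m<4n$ gives
\begin{equation}\label{eq:error}
 K\,\E_T\,e_1(C(x,T))=\sum_{j=1}^{J+1}\sqrt{\frac m{m_j}}\Big(\sqrt n\,\Pr\big[\Bin(|B|,\tfrac{m_j}m)>\ell m_j\big]+2^{-\ell}\Big)\le4\ell n2^{-\ell}.
\end{equation}

Finally, \eqref{eq:clip} gives $W\le\kappa K^2\,\E_{x,T}\big[\bal(C(x,T))\,\sigma_{G(x)}(C(x,T))\big]$. For each $x$, apply \eqref{eq:induction} and \eqref{eq:error} with $B=G(x)$; the function $\pi_1$ does not depend on $B$. Since $\sqrt{m_1}=\sqrt m/K$, we obtain
\[
 \frac W{\sqrt m}\le64\kappa\ell^{3/2}\Big(K\,\E_{C\sim\cR_p}[\bal(C)\pi_1(C)]+4\ell n2^{-\ell}\Big).
\]
By \eqref{eq:alpha} and \eqref{eq:union}, the first term in the parentheses is at most $\kappa K\alpha_0(\zo^n)\le2\kappa P$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Alarms and queries}

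We now allow the input to be a random function. This lets us treat random thresholds and random embeddings together.

\begin{proposition}\label{prop:cost}
Let $\Gamma\ge1$, and let $f$ be a random Boolean function with $\E\,\NS_t(f)\le\Gamma\sqrt t$ for all $t\in(0,1]$. Then \textsc{Round} raises an alarm with probability $O(\ell^2\Gamma/K)$ and makes $O(\ell^6K\Gamma)$ queries in expectation.
\end{proposition}

\begin{proof}
Let the round continue after it halts, which can only increase both quantities. There are at most $\ell$ values of $m$. Fix one, and let $J\ge0$ be least with $m/K^{2J}\le K^2$. Draw the whole tree of subcubes in advance, as if every test in Step~3 of \textsc{Search} passed. At depth $j\le J$ there are $K^j$ potential calls to \textsc{Search}, each on a subcube with law $\cR_{K^{-2j}}$. There are also $\sqrt m$ potential calls to \textsc{Probe}, each at a uniform point of a subcube with law $\cR_{1/m}$.

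By \eqref{eq:ns}, the expected number of alarms is at most
\[
 \sum_{j=0}^JK^j\cdot\frac\Gamma{K^{j+1}}+\sqrt m\cdot16\ell\cdot\frac\Gamma{K\sqrt m}\le\frac{17\ell\,\Gamma}K .
\]

A potential call to \textsc{Search} at depth $j\ge1$ takes place only if its subcube passes its own test. By \eqref{eq:ns}, this has probability at most $\ell^2\Gamma/K^j$. The expected number of calls is thus at most $1+J\ell^2\Gamma\le\ell^3\Gamma$. Apart from its recursive calls and the trials at scales $\tau<1$, each call makes $O(K\ell^2)$ queries. Indeed, it has at most $K$ iterations, and \textsc{Probe} has $O(\log K)=O(\ell)$ scales.

A potential call to \textsc{Probe} performs the trials at a scale $\tau<1$ with probability at most $16\ell\,\Gamma\sqrt{2\tau/m}$, again by \eqref{eq:ns}. These trials cost $O(\ell/\tau)$ queries. Over the $\sqrt m$ potential calls, their expected cost is $O(\ell^2\Gamma/\sqrt\tau)$, and the sum over $\tau\ge1/K^2$ is $O(\ell^2K\Gamma)$. So each value of $m$ costs $O(\ell^5K\Gamma)$ queries in expectation.
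\end{proof}

\subsection{The tester}\label{sec:finish}

Theorem~\ref{thm:main} is the special case of the next theorem in which $f$ is deterministic.

\begin{theorem}\label{thm:random}
There is an algorithm that, given $n$, $\eps\in(0,1]$ and query access to independent copies of a random function $f:\zo^n\to[0,1]$, behaves as follows.
\begin{enumerate}
\item It terminates with probability one, and it rejects only after finding a violated edge in a copy of $f$.
\item If $\E\,d_1(f)>\eps$, it rejects with probability at least $9/10$.
\item If $\Gamma\ge1$ and $\E\,\NS_t(f)\le\Gamma\sqrt t$ for all $t$, it makes $O((\Gamma/\eps)^2\log^{14}(2n/\eps))$ queries in expectation.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:thresholds}, we may replace $f$ by $f_\lambda$ for a uniform $\lambda\in[0,1]$, and so assume that $f$ is Boolean. Let $\ell_0=\lceil c_1\log(2n/\eps)\rceil$ for a large constant $c_1$. The algorithm proceeds in phases $a=1,2,\dots$. Phase $a$ runs up to $\lceil\ell_a^3/\eps\rceil$ rounds with $K=2^a$ and $\ell=\ell_a=\ell_0+a$, each on a fresh copy of $f$. If a round reports an edge, the algorithm rejects. If a round raises an alarm, it moves to the next phase. If no round of the phase halts, it accepts.

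Suppose $\E\,d_1(f)>\eps$. For large $c_1$, Proposition~\ref{prop:halt} shows that a round of phase $a$ halts with probability $\Omega(\eps/\ell_a^{5/2})$. The probability of ever accepting is then at most $\sum_a\exp(-\Omega(\sqrt{\ell_a}))$, which is at most $1/10$ for large $c_1$.

For the query bound we may assume $\Gamma\le\sqrt n$, because $\NS_t(f)\le\min\{1,tn\}\le\sqrt{tn}$ always holds. By Proposition~\ref{prop:cost}, phase $a$, if reached, raises an alarm with probability at most $c_2\ell_a^5\Gamma/(\eps2^a)$, for a constant $c_2$. This bound decreases with $a$. Let $a^*$ be the first phase in which it is at most $1/8$. Then $a^*=O(\log(2n/\eps))$ and $2^{a^*}\lesssim\ell_{a^*}^5\Gamma/\eps$. Phase $a^*+j$ is reached with probability at most $8^{-j}$, which in particular proves termination.

If reached, phase $a$ costs $O(\ell_a^92^a\Gamma/\eps)$ queries in expectation. The quantity $\ell_a^92^a$ grows by a factor between $2$ and $4$ from each phase to the next. The total expected cost is therefore $O(\ell_{a^*}^92^{a^*}\Gamma/\eps)=O(\ell_{a^*}^{14}\Gamma^2/\eps^2)$.
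\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
We bound $\Gamma(f)$ in each case. The first inequality in \eqref{eq:intro} also holds for real-valued functions \cite{Tal93}. Applying it on each subcube $C\sim\cR_t$, and then using Jensen's inequality, gives
\[
 \NS_t(f)\lesssim\E_x\E_{S\subseteq_t[n]}\Big(\sum_{i\in S}\partial_if(x)^2\Big)^{1/2}\le\sqrt t\ \E\|\nabla f\|_2 .
\]
Resampling one coordinate at a time gives $\NS_t(f)\le\min\{1,tI(f)\}\le\sqrt{tI(f)}$. For monotone $f$, we have $I(f)=\E[(2f(x)-1)\sum_i(2x_i-1)]\le\sqrt n$. Intersections of $k$ halfspaces satisfy $\NS_t(f)\lesssim\sqrt{t\log(2k)}$ \cite{Per04,Kan14a}. Polynomial threshold functions of degree $d$ satisfy $\NS_t(f)\le\sqrt t\,(2+\log(1/t))^{O_d(1)}$ \cite{Kan14b}. We use this for $t\ge n^{-2}$, and $\NS_t(f)\le tn\le\sqrt t$ for smaller $t$.
\end{proof}

\section{Testing monotonicity on the unit cube}\label{sec:cube}

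We encode each real coordinate by the Hamming weight of a block of $k$ bits. A random shift makes the encoded point exactly uniform, so we need no smoothness beyond bounded variation.

Let $\rho_r$ be the law of the sum of a $\Bin(r,\frac12)$ variable and an independent uniform variable on $[0,1]$. Let $\psi:[0,k+1]\to[0,1]$ be the distribution function of $\rho_k$. It is an increasing piecewise linear bijection with slope $O(1/\sqrt k)$. For $z=(z_1,\dots,z_n)\in(\zo^k)^n$ and $\xi\in[0,1]^n$, define
\[
 X(z,\xi)=\big(\psi(|z_i|+\xi_i)\big)_{i\in[n]},\qquad F_\xi(z)=f(X(z,\xi)),
\]
where $|z_i|$ is the Hamming weight of $z_i$. If $z$ and $\xi$ are independent and uniform, then $X=X(z,\xi)$ is uniform on $[0,1]^n$. If $f$ is monotone, then so is every $F_\xi:\zo^{nk}\to\bR$.

\begin{lemma}\label{lem:resample}
Let $f\in C^1([0,1]^n)$. Fix $A\subseteq[n]$ and sets $R_i\subseteq[k]$ for $i\in A$. Let $(z,\xi)$ be uniform, and obtain $(z',\xi')$ by resampling, for each $i\in A$, the shift $\xi_i$ and the bits of $z_i$ in $R_i$. Then
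\[
 \E|F_\xi(z)-F_{\xi'}(z')|\lesssim\E\Big(\sum_{i\in A}\frac{|R_i|+1}k\,\partial_if(X)^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We first check that $\rho_r$ is the image of the density $\frac12e^{-|u|}$ under an $O(\sqrt{r+1})$-Lipschitz map. Let $\Psi$ be the distribution function of $\rho_r$. The increasing map $Q_r$ between the two laws has derivative $\min\{\Psi,1-\Psi\}/\Psi'$, evaluated at the image point. By symmetry, it suffices to bound this on intervals $(s,s+1)$ for integers $0\le s\le r/2$. With $Z\sim\Bin(r,\frac12)$, it is at most $\Pr[Z\le s]/\Pr[Z=s]$ there. This ratio is nondecreasing in $s$, by log-concavity of the binomial coefficients. So it is at most $1/\Pr[Z=\lfloor r/2\rfloor]=O(\sqrt{r+1})$.

Now condition on everything that is not resampled. The variables $|z_i|+\xi_i$ for $i\in A$ are independent, and each is distributed as a constant plus $Q_{|R_i|}(U_i)$, with $U$ as in Fact~\ref{fact:bh}. Thus $X_i$ is an $O(\sqrt{(|R_i|+1)/k})$-Lipschitz function of $U_i$. Apply Fact~\ref{fact:bh} and the chain rule to $f(X)$ as a function of $U$, and average over the conditioning.
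\end{proof}

\begin{lemma}\label{lem:embed}
Let $f:[0,1]^n\to[0,1]$ and let $\xi$ be uniform. Then, for all $t\in(0,1]$,
\[
 \E_\xi\,\NS_t(F_\xi)\lesssim\sqrt t\ V(f)\qquad\text{and}\qquad
 \E_\xi\,d_1(F_\xi)\ge d_1(f)-O\big(V(f)/\sqrt k\big).
\]
\end{lemma}

\begin{proof}
First let $f$ be any $C^1$ function. Draw $R_i\subseteq_t[k]$ independently, and let $A=\{i:R_i\ne\emptyset\}$. Let $(z',\xi')$ be as in Lemma~\ref{lem:resample}, and let $z''$ be another independent resampling of the same bits of $z$. Then
\[
 \E_\xi\,\NS_t(F_\xi)=\E|F_\xi(z)-F_\xi(z'')|
 \le\E|F_\xi(z)-F_{\xi'}(z')|+\E|F_\xi(z'')-F_{\xi'}(z')| ,
\]
and the two terms on the right are equal. We have $|R_i|+1\le2|R_i|$ for $i\in A$, and the sets $R_i$ are independent of $X$. So Lemma~\ref{lem:resample} and Jensen's inequality bound each term by $O(\sqrt t\,\E\|\nabla f\|_2)$. Applying the same lemma with $A=[n]$ and all $R_i=\emptyset$ gives, for independent uniform $z,\xi,\xi'$,
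\begin{equation}\label{eq:shift}
 \E|F_\xi(z)-F_{\xi'}(z)|\lesssim\E\|\nabla f\|_2/\sqrt k .
\end{equation}
In both estimates, the left-hand side evaluates $f$ only at uniformly distributed points, so it is continuous in $f\in L^1$. Both estimates therefore hold for general $f$, with $V(f)$ in place of $\E\|\nabla f\|_2$.

It remains to bound the distance. Fix $\xi$, and let $H$ be a monotone function closest to $F_\xi$ in $L^1$. The function $F_\xi$ is invariant under permutations within the blocks. By averaging $H$ over these permutations, we may assume that $H$ is a monotone function of $(|z_1|,\dots,|z_n|)$. Substituting $\min\{k,\lfloor\psi^{-1}(x_i)\rfloor\}$ for $|z_i|$ gives a monotone function on $[0,1]^n$, whose value at $X(z,\xi')$ is $H(z)$ for almost every $\xi'$. Hence
\[
 d_1(f)\le\E_{z,\xi'}|F_{\xi'}(z)-H(z)|\le d_1(F_\xi)+\E_{z,\xi'}|F_{\xi'}(z)-F_\xi(z)| .
\]
Average over $\xi$ and apply \eqref{eq:shift}.
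\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
For item 1, choose $k=\Theta(\Gamma^2/\eps^2)$ large enough that $d_1(f)>\eps$ implies $\E\,d_1(F_\xi)>\eps/2$. Run the algorithm of Theorem~\ref{thm:random} on the random function $F_\xi$, in dimension $nk$ and with parameter $\eps/2$. Each query to $F_\xi$ is one value query to $f$, and a monotone $f$ is never rejected. By Lemma~\ref{lem:embed}, the expected cost is $O((\Gamma/\eps)^2\log^{14}(2n\Gamma/\eps))$. Stop and accept once the cost reaches ten times this bound. By Markov's inequality, a far function is still rejected with probability at least $0.8$.

For item 2, we reduce to a bounded range. The uniform measure on the cube is a $1$-Lipschitz image of the standard Gaussian measure, so Gaussian concentration gives $\Pr[|f-\E f|>sL]\le2e^{-s^2/2}$ for all $s>0$. For $s=\sqrt{2\ln(4L/\eps)}\ge1$, integrating this bound gives $\E(|f-\E f|-sL)^+\le\eps/2$.

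Query a uniform point $x_0$, and truncate the values of $f$ to the interval of radius $R=(s+3)L$ around $f(x_0)$. With probability at least $0.97$ we have $|f(x_0)-\E f|\le3L$, and then the truncation moves $f$ by at most $\eps/2$ in $L^1$. Rescale the truncated function to a function $\tilde f$ with range $[0,1]$. Then $V(\tilde f)\le\Lip_2(\tilde f)\le L/(2R)\le1$, and $\tilde f$ is monotone whenever $f$ is. If $d_1(f)>\eps$, then $d_1(\tilde f)>\eps/(4R)$ with probability at least $0.97$.

Apply item 1 to $\tilde f$ with $\Gamma=1$ and parameter $\eps/(4R)$. The cost is as claimed, and a far function is rejected with probability at least $0.97\cdot0.8>2/3$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Both constructions hide one large entry in a Gaussian vector, in such a way that each query reveals at most two linear measurements of the vector. The next lemma is a standard argument from adaptive sensing (see \cite{ACD13}).

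\begin{lemma}\label{lem:sensing}
Let $\gamma$ be a standard Gaussian vector in $\bR^D$, let $u$ be an independent uniformly random standard basis vector, and let $a\ne0$. Suppose an algorithm makes $Q$ adaptive measurements $\langle v,w\rangle$ of a vector $w$, and its acceptance probabilities for $w=\gamma$ and $w=\gamma+au$ differ by at least $0.3$. Then $Q\gtrsim\min\{D,D/a^2\}$.
\end{lemma}

\begin{proof}
We may assume that $Q\le D$ and that the algorithm is deterministic. By Gram--Schmidt, we may also assume that its measurement vectors $v_1,\dots,v_Q$ are orthonormal. Let $P_0$ be the law of the answers for $w=\gamma$, and let $P_i$ be their law when $a$ is added to coordinate $i$. Given the earlier answers, answer $j$ has law $N(0,1)$ under $P_0$ and $N(av_{j,i},1)$ under $P_i$. The chain rule for relative entropy gives
\[
 \frac1D\sum_{i=1}^D\mathrm{KL}(P_0\|P_i)=\frac{a^2}{2D}\,\E_{P_0}\sum_{j=1}^Q\|v_j\|_2^2=\frac{a^2Q}{2D}.
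\]
By convexity and Pinsker's inequality, the total variation distance between $P_0$ and $\frac1D\sum_iP_i$ is at most $\frac{|a|}2\sqrt{Q/D}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $b=\sqrt{2\ln(200D)}$, so that $\|\gamma\|_\infty\le b$ with probability at least $0.99$. In each part we choose $D$, a shift $a$ with $|a|\ge1$, and functions $f_w$ with the following property. Whenever $\|\gamma\|_\infty\le b$, both $f_\gamma$ and $f_{\gamma+au}$ satisfy the Lipschitz promise, the first is monotone, and the second has distance more than $\eps$ to monotonicity. The acceptance probabilities of a tester then differ by at least $0.3$, so Lemma~\ref{lem:sensing} applies.

To bound distances we use the following observation. If $\varphi'\le-s$ on an interval of length $\lambda$, then $\int|\varphi-g|\ge s\lambda^2/4$ for every nondecreasing $g$. This follows by pairing each point $x$ in the first half of the interval with $x+\lambda/2$.

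\medskip
\noindent\textbf{Item 1.}
Let $q'$ be the exponent dual to $q$. Set $D=n$, $c=L/(8bn^{1/q'})$, $a=-2b-5\eps/c$, and
\[
 f_w(x)=c\sum_{i=1}^n(b+w_i)x_i .
\]
Each query is answered by one measurement of $w$. Suppose $\|\gamma\|_\infty\le b$. The coefficients of $f_\gamma$ lie in $[0,2bc]$, so $f_\gamma$ is monotone and $\Lip_q(f_\gamma)\le2bcn^{1/q'}=L/4$. The shift changes one coefficient by $|a|c=2bc+5\eps\le3L/4$, so $\Lip_q(f_{\gamma+au})\le L$. That coefficient becomes at most $-5\eps$, so $d_1(f_{\gamma+au})\ge5\eps/4$. Since $|a|=b(2+40\eps n^{1/q'}/L)$ and $1-2/q'=2/q-1$, the bound $Q\gtrsim n/a^2$ is the claimed one.

\medskip
\noindent\textbf{Item 2.}
By scaling, assume $L=2$. Let $d\ge1$ be the largest integer with $800\,d\,2^d<1/\eps$; it exists if $c_0$ is large. Then $d\le n/2$ and $2^d\gtrsim1/(\eps\log(1/\eps))$. Write points as $(x,y)\in[0,1]^{n-d}\times[0,1]^d$.

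Let $\beta:\bR\to[0,1]$ be a $C^1$ function that equals $0$ on $(-\infty,0]$, equals $1$ on $[\frac1{4d},\infty)$, and satisfies $|\beta'|\le8d$. For $z\in\{\pm1\}^d$, let $\chi_z(y)=\prod_{j=1}^d\beta\big(z_j(y_j-\frac12)\big)$. At each $y$, there is at most one $z$ for which $\chi_z(y)$ or $\nabla\chi_z(y)$ is nonzero. Set $D=2^d(n-d)$ and $a=10b$. Split $w\in\bR^D$ into blocks $w^z\in\bR^{n-d}$, and define the $C^1$ function
\[
 f_w(x,y)=\sum_{j=1}^dy_j+\frac1{8d}\Big(\sum_{i=1}^{n-d}x_i+\sum_z\chi_z(y)\sin\frac{\langle w^z,x\rangle}b\Big).
\]
A query at $(x,y)$ involves at most one block $w^z$. It is answered by the two measurements $\langle w^z,x\rangle$ and $\langle w^z,v\rangle$, where $v$ is the $x$-part of the query direction.

The partial derivatives in the $y_j$ always lie in $[0,2]$. Suppose $\|\gamma\|_\infty\le b$. The partial derivatives in the $x_i$ are nonnegative for $w=\gamma$, and have magnitude at most $12/(8d)\le2$ for both choices of $w$. So $f_\gamma$ is monotone, and both functions satisfy the promise.

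Now let $w=\gamma+au$, and let $w^z_i$ be the shifted entry, so that $\omega=w^z_i/b\in[9,11]$. Consider a line in direction $x_i$ on which $\chi_z(y)=1$. Along it, the derivative of $f_w$ is $(1+\omega\cos(\omega x_i+\theta))/(8d)$ for some $\theta$. Since $\omega>2\pi+2\pi/3$, the cosine is at most $-1/2$ on a subinterval of $[0,1]$ of length $2\pi/(3\omega)>1/6$. The derivative is at most $-3.5/(8d)$ there. So the restriction of $f_w$ to the line has distance at least $1/(400d)$ to monotonicity. Such lines have total measure $(\frac12-\frac1{4d})^d\ge2^{-d-1}$, and hence $d_1(f_w)\ge1/(800\,d\,2^d)>\eps$.

By Lemma~\ref{lem:sensing}, a tester makes $\Omega(D/b^2)=\Omega\big((n/\eps)/\log^2(n/\eps)\big)$ queries.
\end{proof}

\section{Overview of prior works}\label{sec:prior}

\paragraph{Worst-case bounds.}
The $O(n/\eps)$ edge tester is due to \cite{GGLRS00}. Directed isoperimetry led to the first tester with $o(n)$ queries \cite{CS16}, and then to the nonadaptive $\wO(\sqrt n/\eps^2)$ tester of \cite{KMS18}. On hypergrids and continuous product spaces, \cite{BCS23} achieves $n^{1/2+o(1)}/\eps^2$. For adaptive testers, the exponent in the lower bound rose from $1/4$ \cite{BB16} to $1/3$ \cite{CWX17}, and then to every constant below $1/2$ \cite{CCCPS25}. Theorem~\ref{thm:main} does not improve the worst case. It shows that an input can be costly only if its surface area is large.

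\paragraph{Adaptive testers for structured inputs.}
The closest earlier results are \cite{CSTW17} and \cite{CS19}. Following the tester for regular halfspaces in \cite{BB16}, the halfspace tester of \cite{CSTW17} builds a chain of balanced restrictions, which it analyzes through the weights of the halfspace. We share the idea of restricting repeatedly while staying balanced. In our analysis, Lemma~\ref{lem:transfer} replaces the structure of halfspaces. The tester of \cite{CS19} performs binary search along a random walk. Our \textsc{Probe} serves a similar purpose, and it relies on the notion of persistence from \cite{KMS18}.

\paragraph{Lipschitz functions.}
The model of Theorems~\ref{thm:cube} and~\ref{thm:lower} was introduced in \cite{Fer23}, building on the $L^p$-testing framework of \cite{BRY14}. The lower bounds of \cite{Fer23} hold either in constant dimension or for partial derivative testers. The tester of \cite{Fer24} has two advantages over ours: it is nonadaptive, and its bound holds for the $L^2$ distance. The $\sqrt n$ lower bound in \cite{Fer24} concerns nonadaptive testers that check independent pairs of points or derivatives, so it does not apply to our algorithm.

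\paragraph{Techniques.}
Applying Fact~\ref{fact:kms} to the thresholds of a real-valued function follows \cite{BRY14,CCRSW25}. Smoothing and then rounding a function, in order to relate noise sensitivity to surface area, appears in the surface area testers of \cite{KNOW14,Nee14}. The error estimate in Lemma~\ref{lem:transfer}(c) is the usual proof of the level-one inequality (see \cite{ODo14}). Our branching process is in the spirit of the ``go with the winners'' algorithms of \cite{AV94}. Order-preserving maps from a larger Boolean cube were used for monotonicity testing on hypergrids in \cite{BKKM23}.

\begin{thebibliography}{CCRSW25}
\small

\bibitem[ACD13]{ACD13} E.~Arias-Castro, E.~J. Cand\`es, and M.~A. Davenport. On the fundamental limits of adaptive sensing. \emph{IEEE Trans. Inform. Theory}, 2013.

\bibitem[AV94]{AV94} D.~Aldous and U.~Vazirani. ``Go with the winners'' algorithms. In \emph{FOCS}, 1994.

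\bibitem[BB16]{BB16} A.~Belovs and E.~Blais. A polynomial lower bound for testing monotonicity. In \emph{STOC}, 2016.

\bibitem[BCS23]{BCS23} H.~Black, D.~Chakrabarty, and C.~Seshadhri. A $d^{1/2+o(1)}$ monotonicity tester for Boolean functions on $d$-dimensional hypergrids. In \emph{FOCS}, 2023.

\bibitem[BH97]{BH97} S.~G. Bobkov and C.~Houdr\'e. Isoperimetric constants for product probability measures. \emph{Ann. Probab.}, 1997.

\bibitem[BKKM23]{BKKM23} M.~Braverman, S.~Khot, G.~Kindler, and D.~Minzer. Improved monotonicity testers via hypercube embeddings. In \emph{ITCS}, 2023.

\bibitem[BRY14]{BRY14} P.~Berman, S.~Raskhodnikova, and G.~Yaroslavtsev. $L_p$-testing. In \emph{STOC}, 2014.

\bibitem[CCCPS25]{CCCPS25} M.~Chen, X.~Chen, H.~Cui, W.~Pires, and J.~Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558, 2025.

\bibitem[CCRSW25]{CCRSW25} D.~Chakrabarty, X.~Chen, S.~Ristic, C.~Seshadhri, and E.~Waingarten. Monotonicity testing of high-dimensional distributions with subcube conditioning. In \emph{STOC}, 2025.

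\bibitem[CDST15]{CDST15} X.~Chen, A.~De, R.~A. Servedio, and L.-Y. Tan. Boolean function monotonicity testing requires (almost) $n^{1/2}$ non-adaptive queries. In \emph{STOC}, 2015.

\bibitem[CS16]{CS16} D.~Chakrabarty and C.~Seshadhri. An $o(n)$ monotonicity tester for Boolean functions over the hypercube. \emph{SIAM J. Comput.}, 2016.

\bibitem[CS19]{CS19} D.~Chakrabarty and C.~Seshadhri. Adaptive Boolean monotonicity testing in total influence time. In \emph{ITCS}, 2019.

\bibitem[CSTW17]{CSTW17} X.~Chen, R.~A. Servedio, L.-Y. Tan, and E.~Waingarten. Adaptivity is exponentially powerful for testing monotonicity of halfspaces. In \emph{RANDOM}, 2017.

\bibitem[CWX17]{CWX17} X.~Chen, E.~Waingarten, and J.~Xie. Beyond Talagrand functions: new lower bounds for testing monotonicity and unateness. In \emph{STOC}, 2017.

\bibitem[DRST09]{DRST09} I.~Diakonikolas, P.~Raghavendra, R.~A. Servedio, and L.-Y. Tan. Average sensitivity and noise sensitivity of polynomial threshold functions. arXiv:0909.5011, 2009.

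\bibitem[Fer23]{Fer23} R.~Ferreira Pinto Jr. Directed Poincar\'e inequalities and $L^1$ monotonicity testing of Lipschitz functions. In \emph{RANDOM}, 2023.

\bibitem[Fer24]{Fer24} R.~Ferreira Pinto Jr. Directed isoperimetry and monotonicity testing: a dynamical approach. In \emph{FOCS}, 2024.

\bibitem[GGLRS00]{GGLRS00} O.~Goldreich, S.~Goldwasser, E.~Lehman, D.~Ron, and A.~Samorodnitsky. Testing monotonicity. \emph{Combinatorica}, 2000.

\bibitem[Kan14a]{Kan14a} D.~M. Kane. The average sensitivity of an intersection of half spaces. In \emph{STOC}, 2014.

\bibitem[Kan14b]{Kan14b} D.~M. Kane. The correct exponent for the Gotsman--Linial conjecture. \emph{Comput. Complexity}, 2014.

\bibitem[KMS18]{KMS18} S.~Khot, D.~Minzer, and M.~Safra. On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM J. Comput.}, 2018.

\bibitem[KNOW14]{KNOW14} P.~Kothari, A.~Nayyeri, R.~O'Donnell, and C.~Wu. Testing surface area. In \emph{SODA}, 2014.

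\bibitem[Nee14]{Nee14} J.~Neeman. Testing surface area with arbitrary accuracy. In \emph{STOC}, 2014.

\bibitem[O'D14]{ODo14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[Ope26]{Ope26} OpenAI. Average sensitivity of polynomial threshold functions. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Per04]{Per04} Y.~Peres. Noise stability of weighted majority. arXiv:math/0412377, 2004.

\bibitem[PRW22]{PRW22} R.~K.~S. Pallavoor, S.~Raskhodnikova, and E.~Waingarten. Approximating the distance to monotonicity of Boolean functions. \emph{Random Structures \& Algorithms}, 2022.

\bibitem[Tal93]{Tal93} M.~Talagrand. Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem. \emph{Geom. Funct. Anal.}, 1993.

\end{thebibliography}

\end{document}
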